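# The matrix Bochner problem in every order, for ordinary and exceptional polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, up to Darboux transformation, the matrix orthogonal polynomials that are eigenfunctions of a symmetric differential operator. The matrix size and the order of the operator are arbitrary, and finitely many degrees may be missing. Every such family comes from a direct sum of Hermite, Laguerre, Jacobi and bilateral Jacobi systems, composed with linear, quadratic or Chebyshev changes of variable. No fullness hypothesis is needed.

## 1. Introduction

### 1.1. Previous results

Bochner's theorem says that the only scalar polynomials that are orthogonal for a positive weight and are eigenfunctions of a second-order operator are those of Hermite, Laguerre and Jacobi. Its hypotheses have been relaxed in three directions.

* **Matrix coefficients.** Durán [D] posed the matrix Bochner problem. Casper and Yakimov [CY] solved it for second-order operators with positive leading coefficient, assuming that the algebra of all eigenoperators is *full*. The weight is then a Darboux transform of a direct sum of classical weights $w_i$, and it equals $T^*\operatorname{diag}(w_i)T$ with $T$ rational. Bono Parisi and Pacharoni [BP] found non-full solutions of every size $N\ge2$. The general case remained open.
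* **Missing degrees.** García-Ferrero, Gómez-Ullate and Milson [GGM] proved that scalar second-order exceptional families are Darboux transforms of classical ones. Exceptional matrix families were constructed in [KMR] and [BDZ]. I know of no classification of them.
* **Higher order.** Castillo and Shapiro [CS] recently solved the Bochner–Krall problem, which is the scalar case with a three-term recurrence.

We treat all three directions at once.

### 1.2. The setting

We use column vectors, and $\mathbb N=\{0,1,\dots\}$. A **weight** is an $N\times N$ matrix measure $d\mu=W\,d\tau$ on $\mathbb R$ such that:

* $\tau$ is a positive measure with infinite support;
* $W(x)\ge0$, and $W(x)>0$ outside a finite set;
* $\int e^{a|x|}\|W\|\,d\tau<\infty$ for some $a>0$.

On a bounded interval the last condition is just integrability. Point masses are allowed. The weight defines an inner product $\langle f,g\rangle=\int g^*\,d\mu\,f$ on $V=\mathbb C[x]^N$.

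A **Bochner system** is a triple $(\mu,U,D)$. Here $U\subset V$ has finite codimension, and $D$ is a matrix differential operator of any order with rational coefficients. We require that $D$ is symmetric on $U$ and that $U$ is spanned by eigenvectors of $D$. The system is **nondegenerate** if the eigenspaces are finite-dimensional. This holds, for example, if the leading coefficient of $D$ is generically invertible.

The matrix Bochner problem is contained in the case $U=V$, because the algebra of eigenoperators is spanned by symmetric operators [GT]. Exceptional families have $U\ne V$.

### 1.3. The basic systems

A **basic system** is one of the following spaces $\mathcal A$, with inner product $\int g^*f\,dy$ and operator $\Delta$. We write $\partial=d/dy$.

**(H)** $\mathcal A=e^{-y^2/2}\mathbb C[y]$ on $\mathbb R$, with $\Delta=\frac12(-\partial^2+y^2-1)$.

**(L)** $\mathcal A=y^{\alpha/2}e^{-y/2}\mathbb C[y]$ on $(0,\infty)$, where $\alpha>-1$, with $\Delta=-\partial y\partial+\frac{\alpha^2}{4y}+\frac y4-\frac{\alpha+1}2$.

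**(J)** $\mathcal A=(1-y)^{\alpha/2}(1+y)^{\beta/2}\mathbb C[y]$ on $(-1,1)$, where $\alpha,\beta>-1$, with
$$\Delta=-\partial(1-y^2)\partial+\frac{\alpha^2}{2(1-y)}+\frac{\beta^2}{2(1+y)}.$$

**(B)** Let $S_+,S_-$ be noncommuting Hermitian $2\times2$ matrices with eigenvalues $\pm\alpha/2$ and $\pm\beta/2$ respectively, where $0<\alpha,\beta<1$. The space $\mathcal A$ consists of the functions $f:(-1,1)\to\mathbb C^2$ such that

* $(1-y)^{-S_+}f$ extends holomorphically to $\mathbb C\setminus(-\infty,-1]$,
* $(1+y)^{-S_-}f$ extends holomorphically to $\mathbb C\setminus[1,\infty)$,

and both extensions have polynomial growth at infinity. The operator $\Delta$ is the one in (J), acting on each component.

Each $\mathcal A$ is a free $\mathbb C[y]$-module of rank $\nu$, where $\nu=2$ in (B) and $\nu=1$ otherwise. It has an orthogonal basis $\varphi_s$ with $\Delta\varphi_s=t(s)\varphi_s$:

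* in (H) and (L), $s\in\mathbb N$ and $t(s)=s$;
* in (J), $s\in\frac{\alpha+\beta}2+\mathbb N$ and $t(s)=s(s+1)$;
* in (B), $t(s)=s(s+1)$, and the indices are given in Lemma 2.1.

A **folding** is a substitution $x=F(y)$ where, up to a real affine change of $x$,
$$F=y\ \text{ in all cases},\qquad F=(y-b)^2,\ b\in\mathbb R,\ \text{ in (H)},\qquad F=T_d(y)\ \text{ in (J), (B)}.$$
Here $T_d$ is the Chebyshev polynomial. Put $d=\deg F$. The first $\nu d$ eigenfunctions form a basis of $\mathcal A$ over $\mathbb C[x]$. Let $\Psi$ be the $\nu\times\nu d$ matrix with these columns. In this basis the weight is
$$W_{\mathcal A}(x)=\sum_{F(y)=x}\frac{\Psi(y)^*\Psi(y)}{|F'(y)|}.\tag{1}$$

A **model** is a finite orthogonal sum $\mathcal M=\bigoplus_j\mathcal A_j^{r_j}$ of folded basic systems. Its size is its rank over $\mathbb C[x]$. Given $r_j\times r_j$ polynomial matrices $M_j(t)$, we write $M(\Delta)=\bigoplus_jM_j(\Delta_j)$.

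### 1.4. The theorem

**Theorem.** *Let $(\mu,U,D)$ be a Bochner system.*

**(a)** *There are a model $\mathcal M$, mutually adjoint differential operators $P:\mathcal M\to U$ and $P^\dagger:U\to\mathcal M$, polynomial matrices $M_j,G_j,H_j$ with $\det G_j\not\equiv0$, and a nonzero polynomial $p$, such that with $Q=H(\Delta)P^\dagger$,*
$$DP=P\,M(\Delta),\qquad P^\dagger P=G(\Delta),\qquad QP=p(M(\Delta)),\qquad PQ=p(D).$$
*For all but finitely many $\lambda$, the $\lambda$-eigenspace of $D$ in $U$ is spanned by the polynomials $P(v\varphi_s)$, where $\varphi_s\in\mathcal A_j$ and $M_j(t(s))v=\lambda v$.*

**(b)** *If the system is nondegenerate, then $\mathcal M$ has size $N$, and $P$ has finite-dimensional kernel and cokernel. Apart from finitely many point masses,*
$$d\mu=T(x)^*\big(W_1(x)\oplus\dots\oplus W_m(x)\big)T(x)\,dx,$$
*where $T\in GL_N(\mathbb C(x))$ and the $W_j$ are weights of the form (1) on a common interval.*

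*Conversely, let $\mu$ be a weight. Suppose a differential operator $P$ maps a model onto a subspace $U\subset V$ of finite codimension and has a differential adjoint with $P^\dagger P=G(\Delta)$, $\det G_j\not\equiv0$. Then $(\mu,U,P\Delta^kP^\dagger)$ is a nondegenerate Bochner system for large $k$.*

Thus only Hermite systems occur on the whole line. On a half-line there are Laguerre and quadratically folded Hermite systems. On a bounded interval there are the Chebyshev foldings of (J) and (B).

**What is new.** For order two and $U=V$, the theorem solves the matrix Bochner problem without the fullness and leading-coefficient hypotheses of [CY]. For $U\ne V$ it is the matrix analogue of [GGM]. It holds in every order, which for exceptional families is new even when $N=1$.

The examples of [BP] fit because $P$ may shift degrees differently on different summands. Section 2.2 shows that the formula $T^*\operatorname{diag}(w_i)T$ with classical $w_i$ is false in general.

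The building blocks are known constructions. Folding comes from [DV, DG], and (B) is a form of the bilateral associated Jacobi system of [GH, IJ]. The new statement is that the list is exhaustive.

**Scope.** As in [CY] and [GGM], the classification is up to Darboux transformation; we do not enumerate the operators $P$. For ordinary scalar polynomials, [CS] is more precise and needs neither positivity nor an exponential moment.

**Method.** Section 4 attaches an algebraic curve to the system, using a positive involution as in [CY]. Section 5 shows that each end of the support uses up at least $\frac12$ of the Euler characteristic of this curve, which is at most $1$. This argument is inspired by the theory of rigid local systems. Section 6 reads off the weight from the case of equality, and Section 7 constructs $P$.

## 2. Properties of the basic systems

Put $\mathcal D=\mathbb C(y)[\partial]$ and $E=\mathbb C(y)\mathcal A$. The *growth* $|f|$ of $f\in E$ is its order of growth at $y=\infty$, ignoring the exponential factor in (H) and (L). Thus $|\varphi_s|=s$.

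### 2.1. The bilateral system

In case (B), the matrices $A_\pm=e^{2\pi iS_\pm}$ are noncommuting elements of $SU(2)$. Hence $A_+A_-$ has eigenvalues $e^{\pm2\pi i\kappa}$ with $0<\kappa<\frac12$.

**Lemma 2.1.** *In case (B), $\mathcal A$ has an orthogonal eigenbasis $\varphi_s$, $s\in\pm\kappa+\mathbb N$, with $|\varphi_s|=s$ and eigenvalues $s(s+1)$. The pair $\varphi_\kappa,\varphi_{-\kappa}$ is a $\mathbb C[y]$-basis with constant determinant.*

*Proof.* Near $y=1$, use an orthonormal eigenbasis of $S_+$. The components of $f\in\mathcal A$ are $(1-y)^{\pm\alpha/2}$ times holomorphic functions. They are square integrable, and $\Delta$ preserves their form. The boundary term $(1-y^2)(g^*f'-g'^*f)$ is $O((1-y)^{1-\alpha})$. The same reasoning applies at $-1$, so $\Delta$ is symmetric on $\mathcal A$.

For $s\in\pm\kappa+\mathbb N$, the Fuchsian equation $\Delta u=s(s+1)u$ has exponents $\pm\alpha/2$ and $\pm\beta/2$ at the endpoints. Its solutions have orders $s$ and $-s-1$ at infinity. An irreducible pair in $SL_2$ is determined up to conjugacy by its two traces and the trace of its product. So there is a vector solution $\varphi_s$ with monodromy $A_\pm$, unique up to a factor. It lies in $\mathcal A$.

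In an eigenbasis of the monodromy at infinity, the components of $\varphi_s$ have orders
$$(s,\,-s-1)\ \text{ for }s\in\kappa+\mathbb N,\qquad(-s-1,\,s)\ \text{ for }s\in-\kappa+\mathbb N.\tag{2}$$
The determinant of two elements of $\mathcal A$ is entire and of polynomial growth, hence a polynomial. By (2), $\det(\varphi_\kappa,\varphi_{-\kappa})$ is a nonzero constant. Cramer's rule now gives the $\mathbb C[y]$-basis. The $\varphi_s$ are triangular with respect to the functions $y^n\varphi_{\pm\kappa}$, so they form a basis. They are orthogonal because their eigenvalues are distinct. ∎

### 2.2. Folded systems

As $s$ runs over the first $\nu d$ indices, the functions $x^n\varphi_s$ have each possible growth exactly once. This proves the basis statement before (1). It also shows that $\Delta$ does not raise the degree in $x$.

An interior point of the support has $d$ distinct real preimages, and evaluation at them identifies the fibre with $\mathbb C^{\nu d}$. So (1) is positive definite. Thus every folded basic system solves the ordinary second-order matrix Bochner problem.

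These weights need not have the form $T^*\operatorname{diag}(w_i)T$ with classical $w_i$. For folded (H), one entry is $x^{-1/2}e^{-x-b^2}\cosh(2b\sqrt x)$, which rules this out when $b\neq0$.

For (B) with $x=y$, continuation around $\pm1$ sends $\Psi^*H\Psi$ to $\Psi^*A_\pm HA_\pm\Psi$. If the two continuations commute on $\Psi^*\Psi$, then $A_+A_-$ commutes with $A_-A_+$. These two matrices are conjugate and distinct, so they are inverse to each other. This gives $A_+^2=A_-^{-2}=-1$. Hence, unless $\alpha=\beta=\frac12$, the weight has nonabelian monodromy, whereas $T^*\operatorname{diag}(w_i)T$ has abelian monodromy.

### 2.3. Strings of eigenfunctions

The *companion* of (J) is the system with parameters $(\alpha+1,\beta)$. The companion of (B) has monodromy $(-A_+,A_-)$ and parameters $(1-\alpha,\beta)$. After multiplication by $(1-y)^{-1/2}$, the companion becomes a subspace $\mathcal A'\subset E$. It has an operator $\Delta'\in\mathcal D$ and the inner product $\int g^*f\,(1-y)\,dy$.

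Put $z=(1-y)/2$ and remove the factor $(1-y)^{\alpha/2}(1+y)^{\beta/2}$, with $-\alpha$ in place of $\alpha$ in case (B). Then $\Delta-t(s)$ becomes a hypergeometric equation with parameters $(a,b;c)$. The operators $\Delta'-t(s\pm\frac12)$ correspond to $(a,b+1;c+1)$ and $(a+1,b;c+1)$.

Gauss's contiguity operators
$$(1-z)\partial_z-b,\qquad z(1-z)\partial_z+c-az$$
map the solution spaces for $(a,b;c)$ and $(a,b+1;c+1)$ to each other. Their composite is $b(a-c)$, which is nonzero for large $s$. The same holds with $a$ and $b$ exchanged.

These operators link the eigenfunctions of large index into **strings** $\dots,\varphi_s,\varphi_{s+1/2},\dots$, whose terms lie alternately in $\mathcal A$ and $\mathcal A'$. There is one string in (J), and there are two in (B). In (H) and (L) there is one string, with step $1$, linked by the classical ladder operators.

**Lemma 2.2.** *The following hold for all sufficiently large indices.*

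**(S1)** *For each fixed shift $h$ along a string, there is a finite-dimensional $Z_h\subset\mathcal D$ with $\varphi_{s+h}\in Z_h\varphi_s$.*

**(S2)** *On a fixed finite-dimensional space of operators of order $\le1$, the map $u\mapsto u\varphi_s$ is injective.*

**(S3)** *For a fixed finite-dimensional $Z\subset\mathcal D$, we have $Z\varphi_s\cap Z\tilde\varphi_{s'}=0$ whenever $\varphi_s$ and $\tilde\varphi_{s'}$ lie in different strings.*

*Proof.* (S1) holds because the linking operators have degree at most one in $s$.

For (S2), suppose $(u_0+u_1\partial)\varphi_s=0$. In (H), (L) and (J), $u_1$ vanishes at all but boundedly many of the simple zeros of $\varphi_s$. For large $s$ this forces $u_1=0$, and then $u_0=0$. In (B), the two components of $\varphi_s$ are linearly independent, so no nonzero operator of order $\le1$ kills both.

For (S3), by (S1) we may assume that both functions lie in $\mathcal A$. An element of the intersection lies in $q^{-1}\mathcal A$ for a fixed polynomial $q$. By (2), its growth is at most $\mathrm{const}-\min(s,s')$. But growth is bounded below on $q^{-1}\mathcal A\setminus\{0\}$. ∎

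## 3. Three preliminary lemmas

Put $\mathcal V=\mathbb C(x)^N$. A **lattice** is a complex subspace $\Lambda$ with $qV\subset\Lambda\subset q^{-1}V$ for some nonzero polynomial $q$. A differential operator maps every lattice into some lattice, and it maps a sufficiently small lattice into any prescribed one. An operator that vanishes on a lattice is zero.

We use two elementary facts.

**(P)** If an operator $A$ preserves $\Lambda_1\subset\Lambda_2$ and $\dim\Lambda_2/\Lambda_1<\infty$, then $p(A)\Lambda_2\subset\Lambda_1$ for some nonzero real polynomial $p$.

**(M)** Let $\mathcal O$ be the space of smooth functions $\mathbb R\to\mathbb C^N$ all of whose derivatives have polynomial growth. Consider a finite sum of derivatives of measures with an exponential moment. If it annihilates polynomials, then it annihilates $\mathcal O$. Indeed, its Fourier transform is analytic in a strip and has zero Taylor series.

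**Lemma 3.1.** *There is a lattice $\bar U$ with $U\subset\bar U\subset V$ such that $(\mu,\bar U,D)$ is a Bochner system.*

*Proof.* For all sufficiently divisible $q$, the space $\bar U=U+qV$ is independent of $q$. It follows that $D\bar U\subset\bar U$.

The form $B(f,g)=\langle Df,g\rangle-\langle f,Dg\rangle$ on $\bar U$ vanishes on $U\times U$, so it has finite rank. Choose a nonconstant real polynomial $h$ with $hV\subset\bar U$, and put $(\delta B)(f,g)=B(hf,g)-B(f,hg)$. Iterated commutators of $D$ with $h$ eventually vanish, so $\delta^nB=0$ for some $n$.

Regard $B$ as an element of $X\otimes X'$, where $X$ and $X'$ are the dual and the antidual of $\bar U$. Then $\delta=h\otimes1-1\otimes h$. This operator is injective when the first factor is a torsion-free $\mathbb C[h]$-module: reduce to a finitely generated free module and compare leading coefficients.

Hence $B\in X_{\rm tors}\otimes X'$. So $B(p(h)\bar U,\bar U)=0$ for some $p\ne0$, and $B(qV,\bar U)=0$ for sufficiently divisible $q$. Since $B$ is skew-Hermitian and $\bar U=U+qV$, we get $B=0$.

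By (P), $D$ is locally finite on $\bar U$. Being symmetric, it is diagonalizable. ∎

From now on we replace $U$ by $\bar U$, so that **$U$ is a lattice**. We return to the original space in Step 4 of Section 7.

**Lemma 3.2.** *For sufficiently divisible $q$, the operator $D$ is symmetric on $U+q\mathcal O$.*

*Proof.* Choose $q$ so that $qV\subset U$ and $Dq$ has polynomial coefficients. Apply (M) to $f\mapsto B(qf,g)$, first for $g\in U$ and then for $g\in q\mathcal O$. ∎

**Lemma 3.3.** *There is a constant $c$ with $\deg D^kf\le\deg f+c$ for all $f\in U$ and all $k$.*

*Proof.* Expand a nonzero scalar operator at infinity as $a=\sum_{i\le\delta}x^ia^{(i)}(x\partial_x)$ with $a^{(\delta)}\ne0$. Put $\deg a=\delta$ and $\bar a=a^{(\delta)}$. Degrees add under multiplication.

Let $u$ be a coordinate row vector. Since $\mathbb C(x)[\partial_x]$ is an Ore domain, there is a relation $\sum_{j=0}^ma_juD^j=0$ with $a_m\ne0$ and $m$ minimal. Suppose $a_m$ has maximal degree among the $a_j$. Then induction on $k$ bounds the degrees of all the rows $uD^k$, as required.

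Otherwise put $\delta=\max_j\deg a_j>\deg a_m$. If $Df=\lambda f$ and $\deg uf=n$, then
$$\sum_{\deg a_j=\delta}\bar a_j(n)\lambda^j=0.$$
For each large $n$, this allows fewer than $m$ values of $\lambda$.

Let $\Xi$ be the operator with rows $u,uD,\dots,uD^{m-1}$. It sends a sum of eigenvectors $\sum f_\lambda$ to $\sum(1,\lambda,\dots,\lambda^{m-1})^T\,uf_\lambda$. By Vandermonde's determinant, the top terms do not cancel when their degree is large. So for each large $n$, the leading coefficients of the elements of $\Xi U$ of degree $n$ lie in a proper subspace of $\mathbb C^m$.

On the other hand, the rows of $\Xi$ are independent. Hence $\Xi C=aI_m$ for some operator matrix $C$ and some scalar operator $a\neq0$. Multiplying on the right by a polynomial, we may assume $C\,\mathbb C[x]^m\subset U$. The elements $a(x^n)v\in\Xi U$, $v\in\mathbb C^m$, then have arbitrary leading coefficients for large $n$. This is a contradiction. ∎

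## 4. The curve of a Bochner system

Say that a differential operator $A$ has adjoint $A^\dagger$ if $\langle Af,g\rangle=\langle f,A^\dagger g\rangle$ on some lattice $qV$. The adjoint is unique, and $A^\dagger A=0$ implies $A=0$. In particular, a self-adjoint nilpotent operator is zero. By (M), the adjoint identity extends to $q\mathcal O$.

Let $\mathcal R$ be the algebra generated by $\mathbb C(x)$ and $D$. It is closed under adjoints. So is its subalgebra $\mathcal R_0$ of elements of order zero, which is finite-dimensional over $\mathbb C(x)$.

If $A$ lies in the radical of $\mathcal R_0$, then $A^\dagger A$ is nilpotent, so $A=0$. Thus $\mathcal R_0$ is semisimple. Each primitive central idempotent $\epsilon'$ is self-adjoint, since otherwise $\epsilon'^\dagger\epsilon'=0$.

The commutators $[A,x]$, for $A\in\mathcal R$ of order $\le1$, form an ideal $\epsilon\mathcal R_0$, where $\epsilon$ is a central idempotent. Choose $\nabla\in\epsilon\mathcal R\epsilon$ with $[\nabla,x]=\epsilon$. The leading coefficient of any element of positive order is a multiple of an iterated commutator with $x$, so it lies in this ideal. Induction on the order gives
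$$\mathcal R=\sum_j\mathcal R_0\nabla^j.$$
The map $[\nabla,\cdot\,]$ is a derivation of $\mathcal R_0$, so it kills central idempotents. These are therefore central in $\mathcal R$.

The primitive central idempotents split $\mathcal V$ into $D$-invariant summands, which are pointwise orthogonal for $\mu$ outside a finite set. Intersecting $V$ and $U$ with a summand gives a Bochner system again. On a summand where $D$ has order zero, it has only finitely many eigenvalues.

**Until Proposition 6.2, we assume that there is one summand and that $D$ has positive order.**

By Tsen's theorem, $\mathcal R_0=M_r(k)$, where $k$ is the function field of a smooth projective curve $Y$. Write $\mathcal V=k^r\otimes_kk^\nu$. The involution gives $Y$ a real structure. Let $Y^\circ$ be $Y$ with the poles of $x$ removed.

Outside a finite set, the adjoint identity for $\nabla$ is a distributional equation $\mu'=\mu C_1+C_2\mu$ with rational $C_1,C_2$. So on each complementary interval, $\mu$ has an analytic density of constant rank. By our hypothesis on $W$, this density is either zero or positive definite. It is positive definite on at least one interval.

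Enlarge the finite set so that $x$ is unramified over its complement. Over a point of positive density, the fibre $\mathbb C^N$ is a sum of spaces $\mathbb C^{r\nu}$, one for each point of $Y$ above it. A real element of $k$ is self-adjoint, and it acts on each of these spaces by its value at the corresponding point. Hence all these points are real, and the spaces are mutually orthogonal.

Call the components of the preimages of the intervals of positive density **arcs**. Let $\Sigma\subset Y^\circ$ be the closure of their union. Then
$$\emptyset\ne\Sigma\subset Y(\mathbb R),\qquad x^{-1}(x(\Sigma))=\Sigma.\tag{3}$$
Let $y\in k$ be any nonconstant real function. Apart from point masses, the inner product is $\int_\Sigma g^*\widehat Wf\,|dy|$, where $\widehat W$ has size $r\nu$.

**Lemma 4.1.** *There are a Hermitian $R\in GL_r(k)$, a matrix $\Gamma\in M_\nu(k)$, and an operator $\widetilde D\in M_r(k[\partial_y])$ that is formally symmetric for $R\,dy$, with the following property. After a finite subdivision, each arc carries an invertible solution of $\Phi'=\Phi\Gamma$ such that*
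$$\widehat W=\pm R\otimes\Phi^*\Phi,\qquad(1\otimes\Phi)\,D\,(1\otimes\Phi)^{-1}=\widetilde D\otimes1.\tag{4}$$

*Proof.* By the Skolem–Noether theorem and Hilbert's Theorem 90, the involution on $M_r(k)$ is $A^\dagger=R^{-1}A^*R$ with $R$ Hermitian. So $(R^{-1}\otimes1)\widehat W$ commutes with $M_r\otimes1$. Hence $\widehat W=R\otimes w$, with $w$ definite.

A derivation of $M_r(k)$ differs from an entrywise derivation by an inner one. After correcting $\nabla$ and multiplying by $dx/dy$, we may therefore take $\nabla=\partial_y+1\otimes\Gamma$. Then
$$\nabla+\nabla^\dagger=-R^{-1}R'\otimes1-1\otimes w^{-1}(w'-w\Gamma-\Gamma^*w).$$
This operator lies in $M_r(k)\otimes1$. Hence $w'-w\Gamma-\Gamma^*w=cw$ for a single real $c\in k$. Replacing $\Gamma$ by $\Gamma+c/2$ makes $c=0$. Then $w=\pm\Phi^*\Phi$ for a suitable fundamental matrix $\Phi$. Finally, $D\in M_r(k[\nabla])$, and $\Phi$ conjugates $\nabla$ to $\partial_y$. ∎

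## 5. The Euler characteristic inequality

### 5.1. A generic eigenvalue equation

Fix $q$ as in Lemma 3.2. For a finite set $S\subset\mathbb C$ containing the zeros of $q$, put
$$\widehat{\mathcal V}_S=\bigoplus_{a\in S}\mathbb C((x-a))^N,\qquad\widehat U_S=U+q\bigoplus_{a\in S}\mathbb C[[x-a]]^N.$$
The space $\widehat U_S$ is the adic closure of $U$, so it is $D$-invariant. Fix one such set $S_0$ that contains the finite images of all endpoints of arcs.

Choose a real $\lambda$ such that $L=D-\lambda$ has these properties:

1. $L$ is bijective on $U$.
2. $L$ is injective on $\widehat{\mathcal V}_{S_0}/\widehat U_{S_0}$.
3. $L$ has no inverse among differential operators.

The first two conditions exclude countably many $\lambda$, because both spaces have countable dimension.

The third holds whenever $\lambda$ is transcendental over the field generated by the numerical coefficients of $D$. Indeed, an inverse would be rational in $\lambda$, since its coefficients solve a linear system. Its expansion $-\sum_jD^j\lambda^{-j-1}$ would then bound the orders of all the $D^j$. But the leading coefficient of $D$ is self-adjoint up to sign, so it is not nilpotent.

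Over the Euclidean ring $k[\partial_y]$ we can write $L=A\operatorname{diag}(L_i)A'$ with $A,A'$ invertible. No $L_i$ is zero, by property 1. So $L$ is equivalent to a first-order system of rank $\rho=\sum\operatorname{ord}L_i$. Property 3 gives $\rho>0$.

We use these standard facts about such systems [PS, Wa, Ka].

* At each $b\in Y$ there are $\rho$ formal *exponential parts*. They are polynomials without constant term in a fractional power of $1/z$, where $z$ is a local coordinate. They are permuted by Galois conjugation.
* The *irregularity* $i_b$ is the sum of their degrees in $1/z$, with $\deg0=0$. It vanishes exactly when $b$ is at worst a regular singular point. In that case formal Laurent solutions converge.
* Along a ray, every formal solution is the asymptotic expansion of a true solution, and this expansion can be differentiated.
* On formal Laurent series at $b$, the kernel and the cokernel of $L$ have the same dimension $h_b\le\rho$.
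* (Deligne's index formula [De], [Ka, §2.9].) Let $X\subset Y$ be a sufficiently small affine open set. The index of $L$ on vectors of regular algebraic functions on $X$ is $\rho\chi(X)-\sum_{b\notin X}i_b$.

Define
$$c_b=\frac{\rho-h_b+i_b}\rho\quad(b\in Y^\circ),\qquad c_b=\frac{i_b}\rho\quad(b\notin Y^\circ).$$
These numbers are nonnegative, and almost all of them vanish.

**Proposition 5.1.** $\sum_{b\in Y}c_b\le\chi(Y^\circ)$.

*Proof.* Take a large finite $S\supset S_0$, and put $X=Y^\circ\setminus x^{-1}(S)$. Let $\mathcal V_X$ consist of the vectors regular on $X$. Then
$$\mathcal V_X+\widehat U_S=\widehat{\mathcal V}_S,\qquad\mathcal V_X\cap\widehat U_S=U.$$
Suppose $f\in\mathcal V_X$ equals $L\hat g$ with $\hat g\in\widehat{\mathcal V}_S$. Choose $g\in\mathcal V_X$ with $\hat g-g\in\widehat U_S$. Then $f-Lg\in U=LU$, so $f\in L\mathcal V_X$.

Thus the cokernel of $L$ on $\mathcal V_X$ injects into its cokernel on $\widehat{\mathcal V}_S$. The index formula gives
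$$\rho\big(\chi(Y^\circ)-|x^{-1}(S)|\big)-\sum_bi_b\ \ge\ -\sum_{b\in x^{-1}(S)}h_b.$$
This is the claim. ∎

Since $\chi(Y^\circ)\ge0$, the curve $Y$ has genus zero and $x$ has one or two poles. As $Y$ has real points, we may take $y$ to be a global real coordinate on $Y=\mathbb P^1$.

### 5.2. The ends of the support

For solutions $\psi,\phi$ of $L$ on a small piece of an arc, define
$$[\psi,\phi]=\int\phi^*\widehat W\,L(\zeta\psi)\,dy,$$
where $\zeta$ is a smooth step from $0$ to $1$. This is the constant value of the Lagrange concomitant.

The bracket is nondegenerate. To see this, note that $\phi\mapsto\widehat W\phi$ identifies the solutions of $L$ with those of its formal adjoint. The invertible factors $A,A'$ do not change the pairing, so the claim reduces to the classical one for the scalar operators $L_i$.

Let $\Omega$ be the corresponding bracket for $\widetilde D-\lambda$ and $R$. By (4), the solutions of $L$ are spanned by the products $u\otimes\Phi^{-1}v$, where $(\widetilde D-\lambda)u=0$ and $v\in\mathbb C^\nu$. Moreover,
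$$[u_1\otimes\Phi^{-1}v_1,\ u_2\otimes\Phi^{-1}v_2]=\pm\,\Omega(u_1,u_2)\,v_2^*v_1.\tag{5}$$

Write $f^\sharp(y)=f(\bar y)^*$. The constant $\Omega(u_1,u_2)$ is a bilinear differential expression in $u_1$ and $u_2^\sharp$ with rational coefficients. Thus the system $\widetilde D-\lambda$ is **dual to its complex conjugate**.

**Lemma 5.2.** *Let $b\in Y^\circ$ be an endpoint of an arc. Realize two formal Laurent solutions at $b$ by true solutions $\psi,\phi$ on the adjacent arcs. Then $[\psi,\phi]$ has the same value on both sides of $b$, where its value on a side outside $\Sigma$ is taken to be zero.*

*Proof.* Put $a=x(b)$. Extend each formal solution by zero at the other points above $S_0$. By property 2, it lies in $\widehat U_{S_0}$. In particular it is a power series in $x-a$.

Extend the true solutions by zero on the other sheets. They become $\mathbb C^N$-valued functions of $x$ near $a$ with these Taylor series. If one side of $a$ carries no mass, extend them smoothly to that side.

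Choose cutoffs $\zeta_1,\zeta_2$ of small support, with $\zeta_1=1$ near $a$ and $\zeta_2=1$ near the support of $\zeta_1$. Then $\zeta_1\psi$ and $\zeta_2\phi$ lie in $U+q\mathcal O$. By Lemma 3.2,
$$\langle L(\zeta_1\psi),\zeta_2\phi\rangle=\langle\zeta_1\psi,L(\zeta_2\phi)\rangle=0.$$
A mass at $a$ contributes nothing, because $L\psi$ and $L\phi$ vanish there. The left side is the difference of the two brackets. ∎

A **finite end** is a boundary point of $\Sigma$ in $Y^\circ(\mathbb R)$. An **infinite end** is the germ of an arc tending to a pole of $x$. Let $n_b\in\{0,1,2\}$ be the number of ends at $b$.

**Proposition 5.3.** *We have $c_b\ge n_b/2$ for every $b$.*

1. *If equality holds at a finite end, then $i_b=0$, and the meromorphic solutions form an isotropic subspace of dimension $\rho/2$.*
2. *If equality holds at a pole with $n_b>0$, then all exponential parts of $\Phi$ equal one polynomial $\gamma$. Its real part has degree $n_b$ and tends to $-\infty$ along the ends.*

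*Proof.* At a finite end, Lemma 5.2 gives an isotropic subspace of dimension $h_b$. So $h_b\le\rho/2$. This proves the inequality there, and also statement 1.

Now let $b$ be a pole with $n_b>0$. Place it at $y=\infty$, with one end at $+\infty$. Let $\gamma_i$ be the exponential parts of the rows of $\Phi$, and let $\delta_j$ be those of $\widetilde D-\lambda$. The exponential parts of $L$ are the $\delta_j-\gamma_i$.

The moments of $\mu$ are finite, and $\pm R$ is positive definite and rational. Hence $\int|y|^n\|\Phi\|^2\,dy<\infty$ along each end, for every $n$. It follows that $\operatorname{Re}\gamma_i\to-\infty$ along each end.

Averaging over Galois conjugates shows that the polynomial part of $\gamma_i$ has the same property. A real polynomial that tends to $-\infty$ in $n_b$ directions has degree at least $n_b$. So $\deg(\gamma_i+\gamma_i^\sharp)\ge n_b$.

By duality, the multiset $\{\delta_j\}$ is invariant under $\delta\mapsto-\delta^\sharp$. Therefore
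$$2i_b=\sum_{i,j}\Big(\deg(\delta_j-\gamma_i)+\deg(\delta_j+\gamma_i^\sharp)\Big)\ \ge\ \sum_{i,j}\deg(\gamma_i+\gamma_i^\sharp)\ \ge\ \rho\,n_b.$$

In the case of equality, $\gamma_i\in\{\delta_1,-\delta_1^\sharp\}$ for every $i$. At most one of these two has real part tending to $-\infty$. So all the $\gamma_i$ coincide. Their common value is Galois invariant, hence a polynomial. ∎

Propositions 5.1 and 5.3 leave two possibilities.

* **Interval case.** The function $x$ has one pole, so we can take $x=F(y)$ to be a real polynomial. Then $\chi(Y^\circ)=1$. The set $\Sigma$ has at least two ends, hence exactly two, and it is an interval.
* **Circle case.** The function $x$ has two poles. Then $\chi(Y^\circ)=0$, and there are no ends. So $\Sigma=Y(\mathbb R)$, and the poles are nonreal and conjugate.

In both cases
$$c_b=n_b/2\quad\text{for every }b\in Y.\tag{6}$$

## 6. Identification of the weight

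### 6.1. Local structure and continuation

Let $b\in Y^\circ$ be a point that is not an end. By (6), all the solutions $u\otimes\Phi^{-1}v$ are meromorphic at $b$. So there is a scalar function $g_b$ such that $\Phi/g_b$ and all $u/g_b$ are meromorphic at $b$.

Its logarithmic derivative is meromorphic. We may therefore take $g_b=z^{\sigma_b}e^{\gamma_b}$, where $z$ is a local coordinate and $\gamma_b$ is a polynomial in $1/z$. We take $g_b=1$ at almost all points. Since $\Omega$ takes a nonzero constant value, $g_bg_{\bar b}^\sharp$ is meromorphic at $b$.

At a finite end, or at a pole with $n_b=0$, we have $i_b=0$. So all exponential parts of $\Phi$ and of $\widetilde D-\lambda$ equal one polynomial $\gamma_b$ in $1/z$. Duality gives $\gamma_b+\gamma_{\bar b}^\sharp=0$.

It follows that $R\otimes\Phi^\sharp\Phi$ continues meromorphically along every path in $Y^\circ$ that avoids the ends. It has moderate growth at the poles with $n_b=0$.

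*This continuation agrees with $\widehat W$ along all of $\Sigma$.* Indeed, let $b$ separate two arcs, and continue the weight from the left arc to the right one. The result is $R\otimes\Phi^*H\Phi$, where $\Phi$ belongs to the right arc and $H$ is constant.

All solutions are meromorphic at $b$, and concomitants are constant. So the continued weight gives the same brackets as the weight on the left. By Lemma 5.2, so does the true weight on the right. Formula (5) then gives $\Omega\otimes(H\mp1)=0$, so the two weights agree.

### 6.2. The interval case

Use the local coordinates $z=y-b$. Put $g_b=e^{\gamma_b}$ at the finite ends, and let $\gamma$ be the exponential part of $\Phi$ at infinity. Set
$$g=e^{(\gamma-\gamma^\sharp)/2}\prod_{b\in\mathbb C}g_b.$$
Both $g'/g$ and $gg^\sharp$ are rational. We may therefore *twist* by $g$, that is, replace $(\Phi,R,\widetilde D)$ by $(\Phi/g,\ gg^\sharp R,\ g^{-1}\widetilde Dg)$.

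After this twist, $\Phi$ is locally meromorphic away from the ends and regular singular at the finite ends. Also $e^{-(\gamma+\gamma^\sharp)/2}\Phi$ is regular singular at infinity. Absorbing a sign into $R$, we have $\widehat W=R\otimes\Phi^*\Phi$ on the whole interval, by Section 6.1.

**Lemma 6.1.** *The monodromy of $\Phi$ at a finite end is a positive multiple of a unitary matrix $A$ for which $A+A^*$ is scalar.*

*Proof.* Let $C^{-1}$ be this monodromy. Let $\Theta$ be the monodromy on the solutions of $\widetilde D-\lambda$. Complex conjugation reverses the loop, so $\Omega(\Theta u_1,\Theta^{-1}u_2)=\Omega(u_1,u_2)$. Thus $\Theta$ is self-adjoint for $\Omega$.

The monodromy of $L$ is $\Theta\otimes C$. By (5), its adjoint is $\Theta\otimes C^*$. By Proposition 5.3, the space $\ker(\Theta\otimes C-1)$ equals its own orthogonal complement, which is $\operatorname{im}(\Theta\otimes C^*-1)$. Hence
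$$0=(\Theta\otimes C-1)(\Theta\otimes C^*-1)=\Theta^2\otimes CC^*-\Theta\otimes(C+C^*)+1.$$
If $\Theta$ is not scalar, then $\Theta^2$ and $\Theta$ are linearly independent. So $CC^*$ and $C+C^*$ are both scalar. If $\Theta$ is scalar, then it is real and $(\Theta C-1)(\Theta C-1)^*=0$, which gives the same conclusion. ∎

A further twist by $|y-b|^{i\eta}$, with $\eta$ real, removes the positive factor at the end $b$. The monodromy group of $\Phi$ is now unitary. It has at most two generators, and each has at most two eigenvalues.

A pair of orthogonal projections has irreducible invariant subspaces of dimension at most two [Ha]. So $\mathbb C^\nu$ is an orthogonal sum of irreducible pieces of dimension one or two. A piece of dimension two requires two finite ends. On such a piece the generators do not commute, and they lie in $SU(2)$ because each has two distinct conjugate eigenvalues.

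Normalize $y$ by a real affine map. By Proposition 5.3, the pair $\big(\Sigma,\ e^{(\gamma+\gamma^\sharp)/2}\big)$ becomes, up to a constant factor,
$$(\mathbb R,\ e^{-y^2/2}),\qquad([0,\infty),\ e^{-y/2}),\qquad\text{or}\qquad([-1,1],\ 1).$$

The space $\Phi\,\mathbb C(y)^\nu$ consists of all multivalued functions with the monodromy of $\Phi$, with finitely many poles, and with moderate growth once this exponential is removed. Indeed, if $f$ is such a function, then $\Phi^{-1}f$ is rational. So this space is a pointwise orthogonal sum of spaces $E$ of types (H), (L), (J), (B). The operator $\widetilde D$ preserves each $E^r$.

### 6.3. The folding, and the circle case

Suppose $\Sigma$ is an unbounded interval. By (3), some arbitrarily large values of $x$ have all their preimages in $\Sigma$. So $\deg F\le2$, and $\deg F=1$ if $\Sigma$ is a half-line.

If $\Sigma=[-1,1]$, put $y=(z+z^{-1})/2$. In the circle case, choose a coordinate $z$ in which $\Sigma$ is the unit circle and the poles are $0$ and $\infty$. In both cases $x$ is a Laurent polynomial in $z$, of some degree $d$. Normalize $x(\Sigma)=[-1,1]$. By (3), the preimage of $[-1,1]$ is exactly the unit circle.

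The function $(x+\sqrt{x^2-1})/z^d$ is therefore holomorphic and zero-free on $1<|z|\le\infty$. Its modulus tends to $1$ on the circle, so it is constant. In the interval case this gives $F=\pm T_d$.

In the circle case, after a rotation, $x=\cos d\theta$ for $z=e^{i\theta}$. By Section 6.1, the density with respect to $d\theta$ is single-valued and meromorphic on $\mathbb C^*$, with moderate growth at $0$ and $\infty$. So it is rational in $z$.

Now regard $\mathcal V$ as a vector space over $\mathbb C(y)$, with the new variable $y=\cos\theta$. Adding the contributions of $\theta$ and $-\theta$ gives a rational matrix in $y$ times $(1-y^2)^{-1/2}dy$. This is type (J) with $\alpha=\beta=-\frac12$ and $x=T_d(y)$.

We have proved the following.

**Proposition 6.2.** *For every Bochner system there is a $D$-invariant decomposition $\mathcal V=\mathcal V_0\oplus\bigoplus_{j\ge1}\mathcal V_j$ over $\mathbb C(x)$, pointwise orthogonal outside a finite set, with these properties.*

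* *On $\mathcal V_0$, the operator $D$ has order zero.*
* *Each other summand can be identified with $E^r$ for a folded basic system, in such a way that $D\in M_r(\mathcal D)$. Apart from finitely many point masses, its inner product is $\int g^*Rf\,dy$, with $R\in GL_r(\mathbb C(y))$ positive definite almost everywhere on the interval.*

## 7. Construction of the Darboux transformation

In Steps 1–3 we work in one summand $E^r$ and write $U$ for $U\cap E^r$. A column $u\in\mathcal D^r$ sends $\varphi\in E$ to $u\varphi\in E^r$.

### Step 1. Localizing the eigenfunctions

*There are a finite-dimensional $Z\subset\mathcal D^r$ and an eigenbasis of $U$ with the following property. For every $s_0$, all but finitely many basis elements are sums of eigenfunctions $u\varphi_s$ with the same eigenvalue, where $u\in Z$, $\varphi_s\in\mathcal A$ and $s\ge s_0$.*

Let $U_n=\{f\in U:\deg D^kf\le n\text{ for all }k\}$. These spaces are finite-dimensional and $D$-invariant. By Lemma 3.3, $U_n$ contains all elements of $U$ of degree at most $n-c$. Choose an eigenbasis of each $U_n\ominus U_{n-1}$.

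A rational change of basis alters degrees by a bounded amount, so $|f|=d\deg f+O(1)$. Hence a basis element $\psi\in U_n\ominus U_{n-1}$ has growth at most $dn+c'$. It is orthogonal to all elements of $U$ of growth at most $dn-c'$.

For a sufficiently divisible real polynomial $q(x)$, we have $q\mathcal A^r\subset U$ and $qRU\subset\mathcal A^r$, and
$$\langle\psi,qg\rangle=\int g^*(qR\psi)\,dy\qquad(g\in\mathcal A^r).$$
So the expansion of $qR\psi$ involves only those $\varphi_s$ with $|s-dn|\le c''$.

By (S1), $\psi=u\varphi_s$ with $u$ in a fixed finite-dimensional space and $s=dn+O(1)$. In case (B) there is one such term for each string. Applying (S3) to the equation $(D-\lambda)\psi=0$ shows that each term satisfies this equation separately.

### Step 2. From eigenfunctions to intertwiners

**Lemma 7.1.** *Let $Z\subset\mathcal D^r$ be finite-dimensional, and let $K\in\mathbb C[t,\lambda]$, possibly zero. There are a matrix $P$ over $\mathcal D$ and a square polynomial matrix $M$ with*
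$$DP=PM(\Delta),\qquad K(t,M(t))=0,$$
*such that the following holds for large $s$. The map $v\mapsto P(v\varphi_s)$ is injective, and its image contains every eigenfunction in $Z\varphi_s$ whose eigenvalue satisfies $K(t(s),\lambda)=0$. The same is true for the companion system.*

*Proof.* Let $\mathcal D_1$ be the space of operators of order $\le1$. Division by $\Delta$ gives $\mathcal D^r=\mathcal D_1^r[t]$, where $t$ acts by right multiplication by $\Delta$. Left multiplication by $D$ is $\mathbb C[t]$-linear. Replacing $Z$ by the span of the coefficients of its elements, we may assume $Z\subset\mathcal D_1^r$. Put
$$\mathcal N=\{u\in Z[t]:\ D^ku\in Z[t]\text{ for all }k,\ \ K(t,D)u=0\}.$$
The ranks of the successive kernels stabilize, so finitely many $k$ suffice. Thus $\mathcal N$ is the kernel of a polynomial matrix. It is free and $D$-invariant. Take a basis of $\mathcal N$ as the columns of $P$, and let $M$ be the matrix of $D$ in this basis.

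For all but finitely many values of $t$, this basis specializes to a basis of the kernel of the specialized matrix. Suppose $u\in Z$ and $(D-\lambda)u\varphi_s=0$, with $s$ large. By (S2), $Du\equiv\lambda u$ modulo $t-t(s)$. If also $K(t(s),\lambda)=0$, then $u$ lies in the specialized kernel. Injectivity follows from (S2) as well. ∎

### Step 3. Removing repetitions

Apply Lemma 7.1 with $K=0$ to the space $Z$ of Step 1. Factor $\det(\lambda-M(t(s)))$ into irreducible polynomials $m(s,\lambda)$, monic in $\lambda$. The factors independent of $s$ account for finitely many eigenvalues, and we discard them. Let $\mathfrak M$ be the set of remaining factors.

*There are finitely many $h_i\in\{0,\frac12\}$ and polynomials $\ell_i(s,\lambda)=K_i(t(s),\lambda)$, monic in $\lambda$ and without factors independent of $s$, such that:*

**(∗)** *The polynomials $\ell_i(s+h,\lambda)$, for all $i$ and all $h\in h_i+\mathbb Z$, are pairwise coprime. Every member of $\mathfrak M$ divides one of them.*

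A nonzero translation of $s$ fixes no polynomial that depends on $s$. So in (H) and (L) we take $h_i=0$, and let the $\ell_i$ represent the translation orbits that meet $\mathfrak M$.

In (J) and (B), use the group generated by $s\mapsto s+1$ and $s\mapsto-1-s$. Choose a representative $m_i$ of each orbit that meets $\mathfrak M$. Its stabilizer is trivial or is generated by one reflection.

* If the stabilizer is trivial, put $h_i=0$ and $\ell_i=m_i(s,\lambda)\,m_i(-1-s,\lambda)$.
* Otherwise translate $m_i$ so that the reflection is $s\mapsto2h_i-1-s$ with $h_i\in\{0,\frac12\}$. Put $\ell_i=m_i(s+h_i,\lambda)$.

In both cases $\ell_i$ is invariant under $s\mapsto-1-s$. So it is a polynomial in $s(s+1)$ and $\lambda$, and (∗) holds.

Let $(\mathcal A_i,\Delta_i)$ be $(\mathcal A,\Delta)$ if $h_i=0$, and the companion if $h_i=\frac12$. Consider an eigenfunction $u\varphi_s$ from Step 1 whose eigenvalue $\lambda$ was not discarded. Then $\ell_i(s+h,\lambda)=0$ for one of finitely many pairs $(i,h)$. By (S1), this eigenfunction lies in $Z'\varphi_{s+h}$, where $\varphi_{s+h}\in\mathcal A_i$ and $Z'$ is a fixed finite-dimensional space.

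Apply Lemma 7.1 to $Z'$, $K_i$ and $\Delta_i$. This gives $P_i$ and a matrix $M_i$ of some size $r_i$. Do this in every summand $\mathcal V_j$, $j\ge1$, and assemble the blocks. We obtain a model $\mathcal M=\bigoplus\mathcal A_i^{r_i}$ and an operator $P:\mathcal M\to\mathcal V$ with $DP=PM(\Delta)$. Its image contains all but finitely many eigenspaces of $D$ in $U$.

### Step 4. Domains and adjoints

Define $P^\dagger$ to be zero on $\mathcal V_0$. On each $\mathcal V_j$, let it have the blocks $\omega_i^{-1}P_i^*R$. Here $P_i^*$ is the formal adjoint, and $\omega_i$ is $1-y$ for a companion and $1$ otherwise.

Integration by parts shows that $P$ and $P^\dagger$ are adjoint on sufficiently small lattices. Hence
$$P^\dagger D=M^\sharp(\Delta)P^\dagger,\qquad M^\sharp(t)=M(\bar t)^*.$$

For any nonzero real polynomial $p$ we may make the replacement
$$P\ \to\ p(D)P=P\,p(M(\Delta)),\qquad P^\dagger\ \to\ P^\dagger p(D)=p(M^\sharp(\Delta))P^\dagger.$$
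This preserves everything proved so far, because $p(M_i(t(s)))$ is invertible for large $s$. We make three such replacements.

1. The original space $U$ has finite codimension in the $D$-invariant space $U+P\mathcal M$. By (P), we can arrange that $P\mathcal M$ lies in the original $U$.
2. Apply (P) to $M^\sharp(\Delta)$ on $\mathcal M\subset\mathcal M+P^\dagger U$. This arranges $P^\dagger U\subset\mathcal M$.
3. The form $B(f,g)=\langle Pf,g\rangle-\langle f,P^\dagger g\rangle$ on $\mathcal M\times U$ has finite rank. It satisfies $B(M(\Delta)f,g)=B(f,Dg)$. So its right radical is $D$-invariant and has finite codimension. By (P), we can arrange $B=0$.

Now $P:\mathcal M\to U$ and $P^\dagger:U\to\mathcal M$ are adjoint.

### Step 5. The operator $P^\dagger P$

Blocks from different summands $\mathcal V_j$ are orthogonal. For two blocks in the same summand, put $X=P_l^\dagger P_i$.

Both $X$ and its adjoint raise growth by a bounded amount. So the expansion of $X(v\varphi_s)$ involves only indices at bounded distance from $s$. By (S1) and (S3), for large $s$ it involves only terms $\varphi_{s+h}$ of the same string, where $h\in h_l-h_i+\mathbb Z$.

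The coefficient of $\varphi_{s+h}$ is determined by the inner products
$$\big\langle P_i(v\varphi_s),\ P_l(v'\varphi_{s+h})\big\rangle.$$
The first vector is killed by $\ell_i(s,D)$, and the second by $\ell_l(s+h,D)$. Unless $l=i$ and $h=0$, property (∗) shows that these two polynomials have no common root for large $s$. The inner product is then zero.

Thus, for large $s$, each entry $\xi$ of $X$ satisfies $\xi\varphi_s=0$ if $l\ne i$, and $\xi\varphi_s\in\mathbb C\varphi_s$ if $l=i$. Write $\xi=\sum_k\xi_k\Delta_i^k$ with $\xi_k\in\mathcal D_1$. By (S2), the operator $\sum_k\xi_k\,t(s)^k$ is zero, respectively constant, for all large $s$. So each $\xi_k$ is zero, respectively constant.

Hence $P^\dagger P=G(\Delta)$. For large $s$, the matrix $G_i(t(s))$ is a positive multiple of the Gram matrix of an injective map. So $\det G_i\not\equiv0$.

### Step 6. The factorization

Choose $p_1\ne0$ vanishing at the finitely many omitted eigenvalues. Then $p_1(D)U\subset P\mathcal M$.

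The algebra of matrices over $\mathbb C[t]/(\det G_i)$ is finite-dimensional. So there is $p_2\ne0$ such that $H_0=p_2(M)G^{-1}$ is polynomial in every block. Then $PH_0(\Delta)P^\dagger=p_2(D)$ on $P\mathcal M$.

Put $p=p_1p_2$ and
$$Q=H_0(\Delta)P^\dagger p_1(D)=H(\Delta)P^\dagger,\qquad H=H_0\,p_1(M^\sharp).$$
Then $PQ=p(D)$ and $QP=p(M(\Delta))$.

The image of $P$ is the sum of the $D$-invariant spaces $P_i(\mathbb C^{r_i}\varphi_s)$. For large $s$, the operator $D$ acts on such a space by the matrix $M_i(t(s))$. The remaining $s$ contribute finitely many eigenvalues. This proves part (a).

### Step 7. The nondegenerate case

Here $\mathcal V_0=0$. The cokernel of $P$ is finite-dimensional because only finitely many eigenspaces are omitted. Its kernel is finite-dimensional because that of $G(\Delta)$ is.

Fix a summand $E^r$, and let $r'$ be the number of columns of $P$ that map into it. The operator $p(D)$ has finite-dimensional kernel on a lattice, so it has rank $r$ over the skew field of fractions of $\mathcal D$. Since $p(D)=PQ$, we get $r'\ge r$.

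Diagonalize the Hermitian matrices $G_i(t)$ by congruence over $\mathbb C(t)$, and clear denominators. This gives nonzero columns $u_1,\dots,u_{r'}\in\mathcal D^r$ with
$$u_l^*Ru_i=\delta_{il}\,\omega_i\,g_i(\Delta_i),\qquad0\ne g_i\in\mathbb C[t].$$
Let $v_i\in\mathbb C(y)^r$ be the leading coefficient of $u_i$. Since $R$ is positive, comparing leading coefficients gives
$$v_l^*Rv_i=\delta_{il}\,c_i\,\omega_i\,\sigma^{\deg g_i},\qquad c_i>0.$$
Here $\sigma=1$ in (H), $\sigma=y$ in (L), and $\sigma=1-y^2$ in (J) and (B).

The $v_i$ are therefore independent, so $r'=r$. Hence $\mathcal M$ has size $N$.

Multiplication by $(c_i\omega_i\sigma^{\deg g_i})^{1/2}$ carries $E$ onto the corresponding space of a basic system of the same type. So, outside a finite set, $\mathcal V$ is $\mathbb C(x)$-linearly and pointwise isometric to an orthogonal sum of such spaces with their standard inner products. Let $T$ be the matrix of this isometry in the bases used in (1). Then $d\mu=T^*(\bigoplus W_j)T\,dx$ outside a finite set. The supports of the $W_j$ coincide because $W>0$. This proves part (b).

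### Step 8. The converse

The operator $D=P\Delta^kP^\dagger$ is symmetric on $U=P\mathcal M$, and $DP=P\,\Delta^kG(\Delta)$.

The matrices $G_j(t(s))$ are Hermitian and nonnegative. Since $\det G_j\not\equiv0$, their eigenvalues are bounded below by a fixed power of $t(s)$ for large $s$. So for large $k$, all eigenvalues of $t(s)^kG_j(t(s))$ tend to infinity with $s$. Hence $U$ is spanned by eigenvectors of $D$, and every eigenvalue has finite multiplicity. ∎
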